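\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\dbar}{\bar\partial}
\begin{document}

\title[The local and global Kodaira problems]
{The local and global Kodaira problems are not equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

A compact K\"ahler manifold is easier to understand once it has been placed in a family with a projective one. Kodaira's problem asks when this can be done, and it is found in the literature in two forms. The \emph{local} form [DEP, L] asks whether $X$ has an algebraic approximation, that is, arbitrarily small projective deformations. The \emph{global} form [V1, Hu] asks only whether $X$ is deformation equivalent to a projective manifold. Both answers are positive for surfaces (Kodaira [K1]) and for threefolds (Lin [L]). From dimension $4$ on both are negative, by Voisin [V1], who also treated the bimeromorphic version [V2] and singular specializations [V3].

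Voisin's obstruction lies in the cohomology ring, so it rules out the two forms together. The same is true of all the smooth counterexamples known to us. As far as we know it has remained open whether the two forms are equivalent, in other words whether the existence of an algebraic approximation is a deformation invariant.

We show that it is not. In every dimension $n\geq 6$ we construct a compact K\"ahler manifold which is deformation equivalent to a projective manifold and has no algebraic approximation (Theorem \ref{main}). For $n\geq7$ it can be taken simply connected (Theorem \ref{sc}). The same examples show that approximability is not open in families and does not descend along \'etale double covers (Corollary \ref{cor}). We then show that changing the model does not help: for every $n\geq 11$ there is a K\"ahler $n$-fold, deformation equivalent to a projective manifold, \emph{no} smooth K\"ahler bimeromorphic model of which has an algebraic approximation (Theorem \ref{bim}). All these manifolds are diffeomorphic to projective ones, so no topological invariant can detect their failure.

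The method is to impose a Hodge class which small deformations must respect but the cohomology ring does not see. On a $2$-dimensional torus, the bundle $L\oplus L^{-1}$ can deform in directions where $c_1(L)$ ceases to be of type $(1,1)$. After one summand is twisted by a nontrivial flat line bundle from a second factor, this is no longer possible. As the twist tends to zero, one passes from the second situation to the first. We apply this to a one-parameter family of tori in which projective members are dense, while $L$ exists only on a single non-projective member.

Several ingredients are borrowed. The use of $\PP(\OO\oplus L)$ to force a line bundle to deform is due to Demailly, Eckl and Peternell, who also suggested that a counterexample might come from bundles which fail to deform although their Chern classes stay of Hodge type [DEP, \S3]. Blowing up subtori to record linear algebra, the Galois argument for non-projectivity, and the passage to Kummer-type quotients come from [V1, V2, V3]. Deformations of rank $2$ bundles on non-algebraic tori were studied by Elencwajg and Forster [EF], and in connection with algebraic approximation by Schrack [S].

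\section{Stable submanifolds and stable maps}

By a \emph{family} we mean a proper holomorphic submersion $\mathcal X\to S$ of complex manifolds, with connected base and fibres. Deformation equivalence is the equivalence relation generated by being fibres of one family. A \emph{deformation} of $X$ is a family with a marked fibre $X_0=X$. Its base will be shrunk to a small ball without comment, which identifies the cohomology groups of the fibres. We call $X$ \emph{approximable} if it has a deformation with $X_{u_k}$ projective for some sequence $u_k\to0$. Allowing singular bases gives the same notion: pull back to a resolution of the reduced base and take a convergent subsequence of lifts of the $u_k$.

Small deformations of a compact K\"ahler manifold are K\"ahler [KS] and have the same Hodge numbers. In such a deformation, an integral class which has type $(1,1)$ on all fibres is the class of a line bundle on $\mathcal X$. This follows from the exponential sequence, as $H^2(\mathcal X,\OO)$ is the space of sections of the vector bundle with fibres $H^2(X_u,\OO)$.

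We shall use the following three classical theorems.

\smallskip
\noindent(K) (Kodaira [K2, Theorem 1].) If $Y\subset X$ is a compact submanifold with $H^1(Y,N_{Y/X})=0$, then every deformation $\mathcal X$ of $X$ contains a submanifold $\mathcal Y$ which is a deformation of $Y$ over the same base.

\smallskip
\noindent(H) (Horikawa [Ho, \S8].) If $f:X\to Y$ is a map of compact complex manifolds with $Rf_*\OO_X=\OO_Y$, then for every deformation $\mathcal X$ of $X$ there are a deformation $\mathcal Y$ of $Y$ over the same base and a map $\mathcal X\to\mathcal Y$ over the base extending $f$.

\smallskip
\noindent(R) (Scheja [Sch].) If $Z$ is an analytic subset of codimension $\geq c$ in a complex manifold, then the local cohomology sheaves $\underline H^i_Z(\OO)$ vanish for $i<c$. In particular, removing $Z$ does not change $H^i$ of a vector bundle for $i\leq c-2$.

\begin{lemma}\label{down}
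Let $f:X\to Y$ be a map of compact K\"ahler manifolds with $Rf_*\OO_X=\OO_Y$. If $X$ is approximable, so is $Y$.
\end{lemma}
\begin{proof}
The maps $X_u\to Y_u$ given by (H) are submersive at some point, hence surjective. If $X_u$ is projective, then $Y_u$ is Moishezon and K\"ahler, hence projective.
\end{proof}

This applies to projective bundles, to blow-ups of submanifolds, and to the projection $Y\times\PP^k\to Y$.

\begin{lemma}\label{section}
Let $N$ be a line bundle on a compact K\"ahler manifold $B$ with $H^1(B,N)=0$. Every deformation $\{X_u\}$ of $\PP(\OO\oplus N)$ contains a deformation $\{B'_u\}$ of $B$ such that $c_1(N)$ has type $(1,1)$ on each $B'_u$, and restriction $H^1(X_u,\Z)\to H^1(B'_u,\Z)$ is an isomorphism of Hodge structures.
\end{lemma}
\begin{proof}
One of the two canonical sections has normal bundle $N$. Apply (K) to it. The normal bundle of $B'_u$ in $X_u$ is a holomorphic line bundle with class $c_1(N)$. Restriction on $H^1$ is bijective because it is so for $u=0$.
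\end{proof}

\section{A family of tori and some bundles on it}

Let $\alpha=2^{1/4}e^{\pi i/4}$, so that $\alpha,\bar\alpha,-\alpha,-\bar\alpha$ are the roots of $x^4+2$. Let $V$ be $\C^2$ viewed as a real vector space, and put
$$\phi=\diag(\alpha,-\bar\alpha),\qquad e_j=\phi^j(1,1).$$
The vector $(1,1)$ is cyclic for $\phi$, and $\phi^4=-2$. Hence $e_0,\dots,e_3$ span a $\phi$-stable lattice $\Lambda\subset V$. Define
$$q(z,w)=\re(z_1\bar w_2+z_2\bar w_1),\qquad \omega(z,w)=q(\phi z,w).$$
The form $q$ is symmetric of signature $(2,2)$. Since $q(\phi z,w)=-q(z,\phi w)$, the form $\omega$ is alternating and nondegenerate. Both are integral on $\Lambda$, because
$$q(e_j,e_k)=(-1)^k\bigl(1+(-1)^{j+k}\bigr)\re(\alpha^{j+k})$$
and $\alpha^2=i\sqrt2$.

Write $\partial_j=\partial/\partial z_j$ and $\bar\partial_j=\partial/\partial\bar z_j$. For $|t|<1$ let $J_t$ be the complex structure on $V$ whose vectors of type $(0,1)$ are spanned by
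\begin{equation}\label{v}
v_1=\bar\partial_1+t\partial_1,\qquad v_2=\bar\partial_2-t\partial_2 .
\end{equation}
The tori $T_t=(V,J_t)/\Lambda$ form a family, with holomorphic coordinates $z_1-t\bar z_1$, $z_2+t\bar z_2$, $t$ on the total space. We put $T=T_0$.

\begin{propo}\label{tori}
(i) Each $J_t$ preserves $q$, and every complex structure which preserves $q$ and is close to $J_t$ equals $J_{t'}$ for some $t'$ close to $t$. The form $\omega$ has type $(1,1)$ for $J_t$ only when $t=0$.

(ii) The $t$ for which $T_t$ is projective are dense in the disc.

(iii) $T$ has no nonzero semipositive rational $(1,1)$-class. In particular it contains no divisor and is not projective.
\end{propo}
\begin{proof}
(i) A complex structure preserves $q$ exactly when its $(0,1)$-space is isotropic for the complex bilinear extension of $q$. The only nonzero pairings among the coordinate vectors are $q(\partial_1,\bar\partial_2)=q(\bar\partial_1,\partial_2)=\frac12$. So the span of the vectors $\bar\partial_j+\sum_k c_{jk}\partial_k$ is isotropic if and only if $c_{12}=c_{21}=c_{11}+c_{22}=0$. This gives the first assertion. The second follows from
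\begin{equation}\label{om}
\omega(v_1,v_2)=\tfrac12(\alpha-\bar\alpha)\,t .
\end{equation}

(ii) For any $t$ we can write $V$ as a $q$-orthogonal sum $V_+\oplus V_-$ of $J_t$-complex lines, on which $q$ is positive and negative definite respectively. Choose a rational plane $V'_+$ close to $V_+$. Its orthogonal complement $V'_-$ is rational too. Rotation by a right angle in each of these planes, in the appropriate sense, is a complex structure which preserves $q$ and is close to $J_t$. By (i) it is some $J_{t'}$, and $T_{t'}$ is isogenous to a product of elliptic curves.

(iii) The endomorphism $\phi$ of $T$ acts on $H^{1,1}(T)$ with eigenvalue $\sqrt2$ on the two forms $dz_j\wedge d\bar z_j$, and with eigenvalues $\mp i\sqrt2$ on $dz_1\wedge d\bar z_2$ and $dz_2\wedge d\bar z_1$. The space of rational $(1,1)$-classes is $\phi^*$-stable, and the characteristic polynomial of $\phi^*$ on it is rational. As $-\sqrt2$ is not a root, neither is $\sqrt2$. So every rational $(1,1)$-class is given by a Hermitian matrix with zero diagonal, and such a matrix is semipositive only if it vanishes.
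\end{proof}

On $V\oplus V$ we have the projections $p_1,p_2$ and the nondegenerate integral alternating form
$$m\bigl((x,x'),(y,y')\bigr)=q(x,y')-q(x',y).$$
It has type $(1,1)$ for $J\oplus J$ exactly when $J$ preserves $q$.

\begin{corol}\label{rigid}
Let $I$ be a complex structure on $V\oplus V$ close to $J_0\oplus J_0$. Suppose that $I$ preserves $V\oplus0$, $0\oplus V$ and the diagonal, and that $m$ and $p_1^*\omega$ have type $(1,1)$. Then $I=J_0\oplus J_0$.
\end{corol}
\begin{proof}
The three subspaces force $I=J\oplus J$. Then $J$ preserves $q$ and $\omega$, and Proposition \ref{tori}(i) applies.
\end{proof}

Fix a line bundle $L$ on $T$ with $c_1(L)=\omega$, and put $F=L\oplus L^{-1}$. By (\ref{om}), $L$ extends to no $T_t$ with $t\neq0$. The bundle $F$ does extend.

\begin{propo}\label{bundle}
There are a nonconstant holomorphic function $t(s)$ on a disc $\Delta$, with $t(0)=0$, and a holomorphic rank $2$ bundle $\mathcal F$ on the total space of the family $\{T_{t(s)}\}_{s\in\Delta}$ whose restriction to $T$ is $F$.
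\end{propo}
\begin{proof}
We use Kuranishi's method. Let $\eta=\diag(1,-1)$, and let
$$\mathfrak s=\OO\eta\oplus L^2\oplus L^{-2}$$
be the bundle of traceless endomorphisms of $F$. By Proposition \ref{tori}(iii) and Serre duality, $H^0(L^{\pm2})=H^2(L^{\pm2})=0$. As $\chi(L^{\pm2})=2\int\omega^2\neq0$, the spaces $H^1(L^2)$ and $H^1(L^{-2})$ are nonzero, and they are dual to each other. We identify $(0,2)$-forms with sections by means of $d\bar z_1\wedge d\bar z_2$. Then $H^2(\mathfrak s)$ is spanned by $\eta$.

Give $T$ the flat metric and $L$ a Hermitian metric with constant curvature $-2\pi i\omega$. Let $\nabla$ be the resulting connection on $F$. By (\ref{om}) we have $[\nabla_{v_1},\nabla_{v_2}]=ct\eta$ for a constant $c\neq0$. For an $\mathfrak s$-valued form $a=a_1d\bar z_1+a_2d\bar z_2$, the operators $\nabla_{v_1}+a_1$ and $\nabla_{v_2}+a_2$ therefore commute if and only if
\begin{equation}\label{mc}
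ct\eta+\dbar a+t(\nabla_{\partial_1}a_2+\nabla_{\partial_2}a_1)+[a_1,a_2]=0 .
\end{equation}
Choose harmonic $(0,1)$-forms $\xi^\pm$ with values in $L^{\pm2}$ whose Serre pairing is nonzero, and let $\xi$ be the off-diagonal matrix with entries $\xi^+,\xi^-$. Then $[\xi_1,\xi_2]=(\xi^+\wedge\xi^-)\,\eta$, so its harmonic part is $\gamma\eta$ with $\gamma\ne0$.

Put $a=s\xi+b$, where $b$ lies in the image of $\dbar^*$ and is of Sobolev class $W^{4,2}$. The left side of (\ref{mc}) is a polynomial map of $(s,t,b)$ into the $W^{3,2}$ sections of $\mathfrak s$. Its derivative at the origin with respect to $(t,b)$ is $(t,b)\mapsto ct\eta+\dbar b$, which is an isomorphism by the Hodge theorem. The implicit function theorem gives a holomorphic solution $(t(s),b(s))$. Both components are $O(s^2)$, because $\dbar\xi=0$. Taking harmonic parts in (\ref{mc}) gives
$$c\,t(s)+\gamma s^2=O(s^3),$$
so $t(s)$ is not constant.

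For small $t$, equation (\ref{mc}) together with $\dbar^*a=0$ is a semilinear elliptic system. The usual bootstrap bounds $a(s)$ in every Sobolev norm, uniformly for small $s$. Thus $a$ is smooth on $T\times\Delta$ and holomorphic in $s$. The three operators $\nabla_{v_1}+a_1$, $\nabla_{v_2}+a_2$, $\partial/\partial\bar s$ commute, and so define a holomorphic structure $\mathcal F$ on the pullback of $F$ to the total space. At $s=0$ it is the original one.
\end{proof}

From now on we use only the parameter $s$. We write $\mathcal T\to\Delta$ for the family of Proposition \ref{bundle}, $T_s$ for its fibres, and $F_s=\mathcal F|_{T_s}$. Since $t(s)$ is an open map, \emph{$T_s$ is projective for a dense set of $s\in\Delta$}.

\section{Deformation without approximation}

Let $\mathcal A=\mathcal T\times_\Delta\mathcal T$, with central fibre $A=T\times T$. The class $m$ has type $(1,1)$ on all fibres, so it is the class of a line bundle $\mathcal M_1$ on $\mathcal A$. Put
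$$\mathcal M=\mathcal M_1\otimes(-1)^*\mathcal M_1 ,$$
a line bundle of class $2m$. Let $\sigma_0,\sigma_\infty$ be the two canonical sections of $\PP(\OO\oplus\mathcal M)$. Blow up the two disjoint submanifolds
$$\sigma_0(\mathcal T\times0)\qquad\text{and}\qquad\sigma_\infty(\text{diagonal}).$$
We obtain a family $\mathcal B\to\Delta$ of compact K\"ahler fivefolds with a map $\beta:\mathcal B\to\mathcal A$. The fibre $B_s$ is projective whenever $T_s$ is. Put $B=B_0$.

\begin{propo}\label{base}
Let $\{B'_u\}$ be any deformation of $B$ on whose fibres $\beta^*p_1^*\omega$ has type $(1,1)$. Then the Hodge structure on $H^1(B'_u,\Z)$ is constant, equal to that of $A$.
\end{propo}
\begin{proof}
The map $\beta^*$ identifies $H^1(B,\mathbb R)$ with $(V\oplus V)^*$ and embeds its exterior algebra in $H^*(B,\mathbb R)$. The Hodge structure on $H^1(B'_u)$ is a complex structure $I$ on $V\oplus V$, close to $J_0\oplus J_0$. An exterior form has type $(p,p)$ for $I$ exactly when its class has type $(p,p)$ on $B'_u$. We check the hypotheses of Corollary \ref{rigid}.

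By assumption $p_1^*\omega$ has type $(1,1)$. Hence its kernel $0\oplus V$ is $I$-stable.

The exceptional divisors $E_1,E_2\subset B$ are $\PP^2$-bundles over $T$, with normal bundles of degree $-1$ on the fibres. These normal bundles have no cohomology, so by (K) the $E_j$ deform to divisors $E_{j,u}\subset B'_u$. The kernel of $H^1(B'_u)\to H^1(E_{j,u})$ is a Hodge substructure. It is the annihilator of $V\oplus0$ for $j=1$, and of the diagonal for $j=2$. So these two subspaces are $I$-stable.

Write $\sigma_0,\sigma_\infty$ also for the classes of the sections, pulled back to $B$. We have
$$c_1(B)=\sigma_0+\sigma_\infty-2E_1-2E_2,\qquad \sigma_0\sigma_\infty=0,\qquad \sigma_0-\sigma_\infty=\pm2m .$$
Therefore $4m^2=(c_1(B)+2E_1+2E_2)^2$, which has type $(2,2)$ on $B'_u$. Let $\theta$ be the derivation of the exterior algebra induced by $I$. Its kernel consists of the forms of types $(p,p)$. Thus $0=\theta(m^2)=2m\wedge\theta m$. Since $m$ is nondegenerate on a space of dimension $8$, multiplication by $m$ is injective on $2$-forms. Hence $\theta m=0$, that is, $m$ has type $(1,1)$.
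\end{proof}

We now consider two families of $\PP^1$-bundles, whose fibres are all compact K\"ahler sixfolds:
\begin{align*}
X_P&=\PP\bigl(\OO\oplus\beta^*(L^2\boxtimes P)\bigr)\to B, && P\in\Pic^0(T),\\
X'_s&=\PP(\beta^*p_1^*F_s)\to B_s, && s\in\Delta .
\end{align*}
The first is made into a family by the Poincar\'e bundle. They have a fibre in common, namely $X_\OO=X'_0$.

\begin{theorem}\label{main}
Let $P\neq\OO$. Then $X_P$ is deformation equivalent, through K\"ahler manifolds, to a projective manifold. However, every small deformation of $X_P$ has the non-projective Albanese torus $T\times T$.

Consequently, for every $n\geq6$ there is a compact K\"ahler $n$-fold which is deformation equivalent to a projective manifold and has no algebraic approximation.
\end{theorem}
\begin{proof}
The first family joins $X_P$ to $X_\OO=X'_0$. The second joins $X'_0$ to $X'_s$, which is projective whenever $T_s$ is.

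Put $N=\beta^*(L^2\boxtimes P)$. A nontrivial $P\in\Pic^0(T)$ has no cohomology, and $R\beta_*\OO_B=\OO_A$. By the K\"unneth formula,
$$H^1(B,N)=H^1(A,L^2\boxtimes P)=0 .$$
Let $\{X_u\}$ be a deformation of $X_P$. Lemma \ref{section} gives a deformation $\{B'_u\}$ of $B$, with $H^1(B'_u)\cong H^1(X_u)$, on which $c_1(N)=2\beta^*p_1^*\omega$ has type $(1,1)$. By Proposition \ref{base}, the Albanese torus of $X_u$ is $T\times T$. This is not projective, so neither is $X_u$.

For the last assertion take $X_P\times\PP^{n-6}$ and use Lemma \ref{down}.
\end{proof}

\begin{corol}\label{cor}
(i) $X_\OO$ is approximable, but has arbitrarily small deformations which are not.

(ii) If $P$ has order $2$, the non-approximable manifold $X_P$ has an approximable \'etale double cover.

(iii) If $P\neq\OO$, no single family has both $X_P$ and a projective manifold among its fibres.
\end{corol}
\begin{proof}
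(i) The family $\{X'_s\}$ is an algebraic approximation of $X_\OO$, and $X_P$ tends to $X_\OO$ as $P\to\OO$.

(ii) Let $\tilde T\to T$ be the \'etale double cover which trivializes $P$. The pullbacks of $X_P$ and $X_\OO$ to $T\times\tilde T$ are isomorphic. An \'etale cover of $X_\OO$ extends over the family $\{X'_s\}$, so it is approximable.

(iii) We argue as in [V3]. In such a family, the locus where the Fr\"olicher spectral sequence degenerates is the complement of a proper analytic subset. So it is connected, and it contains both fibres. Over it the holomorphic $1$-forms make up a holomorphic subbundle of the flat bundle $H^1$. This subbundle is flat near $X_P$ by Theorem \ref{main}, hence flat everywhere. The projective fibre would then have Albanese torus $T\times T$, which is impossible.
\end{proof}

Although the proof went through the Albanese torus, the phenomenon does not depend on the fundamental group.

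\begin{theorem}\label{sc}
For every $n\geq7$ there is a simply connected compact K\"ahler $n$-fold which is deformation equivalent, through K\"ahler manifolds, to a projective manifold and has no algebraic approximation.
\end{theorem}
\begin{proof}
By Lemma \ref{down} it suffices to treat $n=7$. Exchanging the two factors of $\mathcal M$ lifts $-1$ to an involution of $\mathcal M$, acting trivially on the fibres over the $2$-torsion points. It induces an involution $\iota$ of $\mathcal B$. The fixed locus of $\iota$ in $B_s$ maps onto the set of $2$-torsion points of $A_s$. It has dimension $\leq2$, since the fibres of $\beta$ do.

Let $\rho:X\to B_s$ be one of the bundles $X_P$ (with $s=0$) or $X'_s$. Put
$$Y=\{(x,x')\in X\times X:\ \rho(x')=\iota\rho(x)\}.$$
This is a $\PP^1$-bundle over $X$. The involution $\tau(x,x')=(x',x)$ has fixed locus $\rho^{-1}(\mathrm{Fix}\,\iota)$, of codimension $\geq4$ in $Y$. Let $\hat Y$ be the blow-up of this locus and $Q(X)=\hat Y/\tau$. Then $Q(X)$ is a smooth sevenfold. It is K\"ahler, being a finite image of a K\"ahler manifold [Va], and it is projective if $X$ is. The construction works in families, because the fixed locus of a fibrewise involution is smooth over the base. So $Q=Q(X_P)$ is deformation equivalent to a projective manifold.

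The map $\hat Y\to A$ induces an isomorphism on $\pi_1$. Hence $Q$ is the quotient of the simply connected manifold $\hat Y\times_A(V\oplus V)$ by the group generated by the maps
$$(y,x)\mapsto(\tau y,\lambda-x),\qquad \lambda\in\Lambda\oplus\Lambda .$$
Each of these has a fixed point, lying over $\lambda/2$. A discontinuous group generated by elements with fixed points, acting on a simply connected manifold, has simply connected quotient [A]. So $Q$ is simply connected.

Now let $P\ne\OO$ and let $\mathcal Q$ be a deformation of $Q$. Each component of the branch divisor $D\subset Q$ is a $\PP^r$-bundle with $r\geq3$, and its normal bundle has degree $-2$ on the fibres. By (K), $D$ extends to a divisor $\mathcal D\subset\mathcal Q$, smooth over the base. The square root of $\OO(D)$ which defines $\hat Y$ extends to $\mathcal Q$, since its class has type $(1,1)$ on every fibre. The extension is a square root of $\OO(\mathcal D)$, because $H^1(\mathcal Q,\OO)=0$. The associated double cover of $\mathcal Q$ is a deformation of $\hat Y$, whose fibre over $u$ is projective if $Q_u$ is. So if $Q$ were approximable, $\hat Y$ would be too. Lemma \ref{down}, applied to $\hat Y\to Y\to X_P$, would then contradict Theorem \ref{main}.
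\end{proof}

\section{The bimeromorphic case}

The blow-ups in $B$ are lost on passing to another model. We therefore replace them by further $\PP^1$-bundles, and take the flat twists from a separate factor.

Let $T'$ be a very general complex torus of dimension $3$. It has no nonzero Hodge classes of degree $2$ or $4$, so its proper analytic subsets are finite. Put $G=A\times T'$. The class of a divisor in $G$ would be a nonzero semipositive Hermitian form vanishing on each of the three factors $T,T,T'$, which is impossible. Thus \emph{every proper analytic subset of $G$ has codimension $\geq2$}.

Let $p_3=p_1-p_2:\mathcal A\to\mathcal T$. For $P=(P_0,\dots,P_3)\in\Pic^0(T')^4$ define line bundles on $G$ by
$$N_0=\mathcal M|_A\boxtimes P_0,\qquad N_j=p_j^*L^2\boxtimes P_j\quad(j=1,2,3).$$
For $\chi\in\Z^4$ write $N^\chi=\bigotimes N_j^{\chi_j}$. We obtain a family of K\"ahler manifolds of dimension $11$,
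$$W_P=\PP(\OO\oplus N_0)\times_G\cdots\times_G\PP(\OO\oplus N_3).$$
Call $P$ \emph{general} if $P_0,\dots,P_3$ are linearly independent over $\Z$.

\begin{lemma}\label{van}
If $P$ is general, $\chi\neq0$ and $Z\subset G$ is a proper analytic subset, then $H^0(G\setminus Z,N^\chi)=H^1(G\setminus Z,N^\chi)=0$.
\end{lemma}
\begin{proof}
A component of $Z$ of codimension $2$ has positive-dimensional fibres over its image in $A$. These fibres must be all of $T'$. So the union of such components is $Z'\times T'$ for an analytic subset $Z'\subset A$. The remaining components have codimension $\geq3$. By (R) we may therefore replace $G\setminus Z$ by $(A\setminus Z')\times T'$. On the fibres $T'$, the bundle $N^\chi$ is a nontrivial element of $\Pic^0(T')$. So all its direct images on $A\setminus Z'$ vanish.
\end{proof}

\begin{theorem}\label{bim}
Let $P$ be general, $k\geq0$ and $W=W_P\times(\PP^1)^k$. Then $W$ is deformation equivalent, through K\"ahler manifolds, to a projective manifold. No compact K\"ahler manifold bimeromorphic to $W$ has an algebraic approximation.
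\end{theorem}
\begin{proof}
When all the $P_j$ are trivial, $W_P$ is the product of $T'$ with the fibre at $s=0$ of
$$\PP(\OO\oplus\mathcal M)\times_{\mathcal A}\PP(p_1^*\mathcal F)\times_{\mathcal A}\PP(p_2^*\mathcal F)\times_{\mathcal A}\PP(p_3^*\mathcal F).$$
The fibre at $s$ is projective when $T_s$ is, and $T'$ deforms to an abelian variety. This proves the first assertion.

Let $X$ be a compact K\"ahler manifold bimeromorphic to $W$. Let $\pi:W\to G$ be the projection and $r=4+k$ its fibre dimension. The Albanese map of $X$ is the map $f_0:X\to G$ induced by $\pi$, and $h^{2,0}(X)=h^{2,0}(G)$. In a deformation $\{X_u\}$ of $X$, the Albanese tori $G_u$ form a deformation of $G$. We claim:
\begin{equation}\label{claim}
c_1(N_0),\dots,c_1(N_3)\ \text{ have type $(1,1)$ on $G_u$ for all small $u$.}
\end{equation}
Granting this, the kernel $H_1(T',\mathbb R)$ of $c_1(N_0)$ is a complex subspace for $G_u$. So $V\oplus V$ inherits a quotient complex structure, for which $m$ and the three forms $p_j^*\omega$ have type $(1,1)$. The kernels of the $p_j^*\omega$ are $0\oplus V$, $V\oplus0$ and the diagonal. By Corollary \ref{rigid}, $G_u$ has $T\times T$ as a quotient. Hence $X_u$ is not projective.

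The condition (\ref{claim}) is analytic in $u$, so it is enough to prove it for a deformation $\mathcal X$ over a disc. Choosing a section, we get a relative Albanese map $f:\mathcal X\to\mathcal G$ extending $f_0$. Each $f_u$ is surjective, since it is submersive at some point.

\smallskip
\emph{Step 1: a relative polarization.} Fix a general fibre $Y$ of $f_0$. It is smooth and bimeromorphic to $(\PP^1)^r$, so $H^{2,0}(Y)=0$. Hence a class $h\in H^2(X,\Q)$ close enough to a K\"ahler class is ample on $Y$. Let $f_*$ denote the Gysin map, which does not depend on $u$, and put $d=f_*(h^r)=\int_Yh^r>0$. Subtract from $h$ the pullback of $f_*(h^{r+1})/((r+1)d)$. This does not change $h|_Y$, and by the projection formula we now have
$$f_*(h^{r+1})=0 .$$
The map $f_u^*:H^{2,0}(G_u)\to H^{2,0}(X_u)$ is injective, hence bijective by comparing dimensions. So on $X_u$ we can write $h=h_1+f^*\gamma$, with $h_1$ of type $(1,1)$ and $\gamma$ of type $(2,0)+(0,2)$. Then
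$$0=f_*(h^{r+1})=f_*(h_1^{r+1})+(r+1)d\,\gamma .$$
The first term on the right has type $(1,1)$, so $\gamma=0$. A multiple of $h$ is therefore the class of a line bundle $\mathcal H$ on $\mathcal X$. After taking a power, we may assume that $\mathcal H|_Y$ is very ample with no higher cohomology.

Put $H=\mathcal H|_X$ and $S=f_{0*}H$. Let $Z\subset G$ be the union of the critical values of $f_0$ and the supports of the $R^if_{0*}H$ for $i>0$. It is a proper analytic subset. Put $U=G\setminus Z$. By base change, the reflexive sheaf $\mathcal E=(f_*\mathcal H)^{**}$ on $\mathcal G$ is locally free at the points of $U$, and $\mathcal E|_U=S|_U$.

\smallskip
\emph{Step 2: the sheaf $S$.} Choose a manifold $\tilde X$ with modifications $a:\tilde X\to X$ and $b:\tilde X\to W$. Then $H_W=(b_*a^*H)^{**}$ is a line bundle on $W$, and
$$S=\pi_*b_*a^*H\subset\pi_*H_W .$$
Every line bundle on $W$ is a product of tautological bundles and a pullback from $G$. Hence $\pi_*H_W$ is a direct sum of line bundles $\Theta\otimes N^\chi$, for a fixed $\Theta\in\Pic(G)$ and various $\chi$, possibly repeated. The summands with a given $\chi$ form a weight space for the natural action of $(\C^*)^4$ on the fibres of $\pi$. With suitable normalizations, the weight is $\chi$.

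Choose some of these summands so that the projection of $S$ to their sum is generically an isomorphism. As $G$ has no divisors, it is an isomorphism outside codimension $2$. Therefore
$$S^{**}=\bigoplus_{\chi\in\Xi}S_\chi,\qquad S_\chi\cong(\Theta\otimes N^\chi)^{\oplus\mu_\chi},\quad\mu_\chi>0,$$
for a finite set $\Xi\subset\Z^4$. By the vanishing of $H^0$ in Lemma \ref{van}, $S_\chi$ maps into the weight space $\chi$ of $\pi_*H_W$.

For general $g\in G$ near $f_0(Y)$, the fibre of $S$ at $g$ defines an embedding of $f_0^{-1}(g)$. So it defines a generically injective rational map on $\pi^{-1}(g)$. It follows that \emph{the differences of elements of $\Xi$ span $\Q^4$}. Otherwise a nontrivial one-parameter subgroup of $(\C^*)^4$ would act on all these sections by one character, and the rational map would be constant along its orbits.

\smallskip
\emph{Step 3: splitting.} Lemma \ref{van} gives $H^1(U,\mathcal{H}om(S_\chi,S_{\chi'}))=0$ for $\chi\ne\chi'$. By Proposition \ref{split} of the Appendix, $\mathcal E=\bigoplus\mathcal E_\chi$ with $\mathcal E_\chi|_U=S_\chi|_U$. The line bundle $\det\mathcal E_\chi$ on $\mathcal G$ restricts to $(\Theta\otimes N^\chi)^{\mu_\chi}$ on $U$, and hence on $G$. Thus
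$$c_1(\Theta)+\sum_j\chi_j\,c_1(N_j)$$
has type $(1,1)$ on every $G_u$, for each $\chi\in\Xi$. Taking differences and using Step 2, we obtain (\ref{claim}).
\end{proof}

\begin{remark}
{\rm By [K1] and [L] the two forms of Kodaira's problem agree in dimension $\leq3$. We do not know whether they agree in dimensions $4$ and $5$. All our examples are uniruled, and the rational curves are essential to the method. For a positive result in the opposite situation, see [M], which gives algebraic approximations of K\"ahler varieties with canonical singularities and nef canonical class.}
\end{remark}

\appendix
\section{Splitting a reflexive sheaf in a family}

In Section 4 we controlled the sheaf $\mathcal E$ only outside a subset of codimension $2$ in the central fibre. This is enough to make a splitting deform. The extension across that subset is an analytic version of Grothendieck's local Lefschetz argument.

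\begin{propo}\label{split}
Let $p:\mathcal G\to\Delta$ be a family over a disc, with central fibre $G$. Let $Z\subset G$ be analytic of codimension $\geq2$, and $U=G\setminus Z$. Let $\mathcal E$ be a reflexive coherent sheaf on $\mathcal G$, locally free at the points of $U$. Suppose that $\mathcal E|_U=S_1\oplus\cdots\oplus S_l$ with
$$H^1(U,\mathcal{H}om(S_i,S_j))=0\qquad(i\neq j).$$
Then, after shrinking $\Delta$, we have $\mathcal E=\mathcal E_1\oplus\cdots\oplus\mathcal E_l$ with $\mathcal E_j|_U=S_j$.
\end{propo}
\begin{proof}
Let $u$ be the coordinate on $\Delta$. Put $\mathcal N=\mathcal{E}nd(\mathcal E)$ and $\mathcal N_k=\mathcal N/u^k\mathcal N$.

Suppose that the given decomposition has been lifted to $\mathcal E/u^k\mathcal E$ over $U$. Locally it lifts to $\mathcal E/u^{k+1}\mathcal E$. Two local lifts differ by an automorphism $1+u^kg$, where the off-diagonal part of $g\in\mathcal{E}nd(\mathcal E|_U)$ is uniquely determined. So the lifts form a torsor under $\bigoplus_{i\ne j}\mathcal{H}om(S_i,S_j)$, and a global lift exists. Letting $e_k$ be multiplication by $j$ on the $j$th summand, we get compatible sections $e_k\in H^0(U,\mathcal N_k)$ for all $k\geq1$.

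Next we extend the $e_k$ across $Z$. The sheaf $\mathcal N$ is reflexive, so locally there is an exact sequence
$$0\to\mathcal N\to\OO^a\to\OO^b\to\mathcal C\to0 .$$
Since $Z$ has codimension $\geq3$ in $\mathcal G$, (R) gives
$$\underline H^0_Z(\mathcal N)=\underline H^1_Z(\mathcal N)=0,\qquad \underline H^2_Z(\mathcal N)\cong\underline H^0_Z(\mathcal C).$$
The last sheaf lies in the $u$-power torsion of the coherent sheaf $\mathcal C$, so it is locally killed by a power of $u$. By compactness, a single power $u^c$ kills $\underline H^2_Z(\mathcal N)$. Enlarge $c$ so that $u^c$ also kills the torsion of the finitely generated module $(R^1p_*\mathcal N)_0$.

Consider the sequences
$$0\to\mathcal N\xrightarrow{\ u^k\ }\mathcal N\to\mathcal N_k\to0 .$$
In any cohomology theory their connecting maps $\delta_k$ satisfy
\begin{equation}\label{conn}
\delta_k\circ\mathrm{red}=u^c\,\delta_{k+c},
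\end{equation}
where $\mathrm{red}:\mathcal N_{k+c}\to\mathcal N_k$ is reduction. In local cohomology we find that $\underline H^0_Z(\mathcal N_k)=0$ and that $\delta_k$ embeds $\underline H^1_Z(\mathcal N_k)$ in $\underline H^2_Z(\mathcal N)$. By (\ref{conn}), reduction is zero on $\underline H^1_Z$. The obstruction to extending $e_k$ locally across $Z$ is the reduction of the obstruction for $e_{k+c}$, so it vanishes. Local extensions are unique, so we obtain compatible sections $e_k\in H^0(G,\mathcal N_k)$.

Now apply (\ref{conn}) to $R^\bullet p_*$. The class $\delta_{1+c}(e_{1+c})\in(R^1p_*\mathcal N)_0$ is torsion, so $\delta_1(e_1)=0$. After shrinking $\Delta$, the section $e_1$ therefore lifts to an endomorphism $e$ of $\mathcal E$.

The coefficients of the characteristic polynomial of $e$ are holomorphic where $\mathcal E$ is locally free, which is the complement of a subset of codimension $\geq2$. They extend to $\mathcal G$, and so are functions of $u$ alone. At $u=0$ the polynomial is $\prod_j(x-j)^{\operatorname{rk}S_j}$. By Hensel's lemma it factors in $\C\{u\}[x]$ into pairwise comaximal factors $\Phi_j(u,x)$ lifting the $(x-j)^{\operatorname{rk}S_j}$. By the Cayley--Hamilton theorem, the sheaves $\mathcal E_j=\ker\Phi_j(u,e)$ give the required decomposition.
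\end{proof}

\end{document}
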